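\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{fact}[tm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\JJ}{\mathcal J}
\newcommand{\XX}{\mathscr X}
\newcommand{\TT}{\mathscr T}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\me}{\widetilde{\alpha}}

\title[The log canonical threshold in topologically trivial families]{The log canonical threshold is constant in topologically trivial families}
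\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the log canonical threshold, the jumping numbers, the minimal exponent and the Hodge spectrum are constant in a topologically trivial family of hypersurface germs, whatever the dimension of the singular locus. For isolated singularities, this goes back to Varchenko.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $f:(\CC^n,0)\to(\CC,0)$ be a non-zero holomorphic germ. Its log canonical threshold is the supremum of the numbers $c$ such that $|f|^{-2c}$ is integrable near the origin. This is an analytic invariant, and so are its refinements: the jumping numbers of the multiplier ideals $\JJ(f^c)$, and the minimal exponent $\me(f)$, i.e.\ the negative of the largest root of the reduced Bernstein--Sato polynomial. Can they change when $f$ is deformed without changing its topology?

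Varchenko \cite{va} showed in 1982 that, for isolated singularities, they cannot. In this paper we obtain the same answer with no restriction on the singularities (Theorem \ref{main}).

\subsection{Topologically trivial families of hypersurfaces}\label{results}$\;$

Let $G(x,t)=f_t(x)$ be holomorphic near the origin of $\CC^n\times\CC$, with $f_t(0)=0$ and $f_0\not\equiv 0$. The $f_t$ need not be reduced. We call $\{0\}\times\CC$ the axis. The family is \emph{topologically trivial} if there is a germ of homeomorphism $h$ of $(\CC^n\times\CC,0)$ which commutes with the projection $t$, preserves the axis, and carries $\{f_0=0\}\times\CC$ onto $\{G=0\}$. We ask for no regularity of $h$ beyond continuity, and for no compatibility with a stratification.

For an isolated singularity, the threshold can be read from the Hodge structure on the cohomology of the Milnor fiber at the origin. In general this fails, since the threshold may be computed along a positive-dimensional subvariety through the origin. A priori, such a subvariety could be present only for $t=0$. It could also deform, but move away from the axis. The following theorem shows that neither happens.

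\begin{tm}\label{main}{\rm({\bf The threshold and its refinements are constant})}
In a topologically trivial family, the following invariants of $f_a$ at the origin do not depend on $a$, for $|a|$ small:
\begin{enumerate}
\item[(i)] the log canonical threshold and, more generally, the set of jumping numbers;
\item[(ii)] the minimal exponent;
\item[(iii)] the multiplicity of the largest root of the Bernstein--Sato polynomial;
\item[(iv)] the Hodge numbers $\dim \gr_F^p H^j(\mathrm{Mil}_{f_a},\CC)_\zeta$ of the generalized eigenspaces of monodromy on the cohomology of the Milnor fiber, for all $p,j,\zeta$, and hence the Hodge spectrum.
\end{enumerate}
\end{tm}

Half of the proof uses much less than topological triviality. It needs only a condition on Euler characteristics, which does not involve the embedding.

\begin{tm}\label{euler}{\rm({\bf Flatness of multiplier ideals})}
Let $t:\XX\to\Delta$ be a holomorphic submersion from a manifold onto a disk, and let $D\subset\XX$ be an effective divisor containing no component of a fiber. Assume that the Milnor fiber of $t|_D$ at every point of $D$ has Euler characteristic one; this holds, e.g., if $D\to\Delta$ is a topological fiber bundle. Then:
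\begin{enumerate}
\item[(i)] for every $c>0$, the sheaf $\OO_\XX/\JJ(cD)$ is flat over $\Delta$, and $\JJ(cD)\cdot\OO_{\XX_a}=\JJ(cD_a)$ for every $a\in\Delta$;
\item[(ii)] if $t$ is proper, then the set of jumping numbers of $(\XX_a,D_a)$, and the minimum over $D_a$ of the minimal exponent, do not depend on $a$.
\end{enumerate}
\end{tm}

For projective hypersurfaces, the assumption can be checked on finitely many numbers.

\begin{cor}\label{proj}
Let $D\subset\PP^n\times\Delta$ be a holomorphic family of hypersurfaces. Assume that, for each $k$, the Euler characteristic of the intersection of $D_a$ with a general $k$-plane does not depend on $a$. Then the conclusions of Theorem \ref{euler} hold.
\end{cor}

\subsection{Earlier work and Zariski's multiplicity question}\label{earlier}$\;$

For isolated singularities, topological triviality implies that the Milnor number is constant; see L\^e--Ramanujam \cite{lr} for the converse direction. The constancy of the spectrum is then due to Varchenko \cite{va}; see also Steenbrink \cite{st}. McLean \cite{mc} showed that the threshold of an isolated singularity is an invariant of the embedded contact type of its link.

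For non-isolated singularities, the results known to us assume a stronger form of equisingularity. Dimca--Maisonobe--Saito--Torrelli \cite{dmst} proved that multiplier ideals, $V$-filtrations and spectra are compatible with restriction to slices transversal to a Whitney stratification. This is the closest predecessor of our Proposition \ref{bc}. Chen--Musta\c{t}\u{a} \cite{cm} proved that the minimal exponent is constant in proper families with a simultaneous log resolution. However, topological triviality implies neither the Whitney conditions \cite{brsp}, nor the constancy of the generic L\^e numbers \cite{fe}. The passage from local topological triviality to a non-characteristic property of nearby cycles goes back to Brian\c{c}on--Maisonobe--Merle \cite{bmm}.

The corresponding question for the multiplicity is Zariski's. It has a positive answer for families of isolated singularities \cite{fp}, and a counterexample for pairs of germs has been announced in \cite{op}. We do not settle it for families of non-isolated singularities, but Theorem \ref{main} gives the following case.

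\begin{cor}\label{zar}
Let $(f_t)$ be a topologically trivial family of polynomials. For $a\neq0$ small, let $m=\mult_0 f_a$, and let $e$ be the dimension of the critical locus of the initial form of $f_a$. If $m=1$, or if $e(m+1)<n$, then $\mult_0f_0=m$.
\end{cor}

\begin{rmk}
Theorem \ref{main} uses a continuous family of homeomorphisms. We make no claim about families of non-isolated singularities whose members are only known to be pairwise homeomorphic.
\end{rmk}

\subsection{Outline}$\;$

\S\ref{notation} fixes conventions and lists the results we quote. \S\ref{core} contains the two technical statements: Proposition \ref{serre}, on subquotients of perverse sheaves that are constant along a topological trivialization, and Proposition \ref{bc}, on restricting the Hodge and $V$-filtrations to a fiber. \S\ref{appl} applies them to hypersurfaces. It also gives two examples, showing that Theorem \ref{main} fails without the embedding, and fails in codimension two.

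\section{Notation}\label{notation}

\subsection{General notation}\label{gennot}$\;$

We work with complex analytic spaces, and with bounded constructible complexes of $\CC$-vector spaces endowed with the middle perversity; see \cite{bbd,ks,sc}. Functors are derived. For a holomorphic function $g$, the nearby and vanishing cycle functors $\psi_g$ and $\phi_g$ are shifted so as to be exact on perverse sheaves, and they include all eigenvalues of monodromy. On a manifold $X$ we set
\[
\Psi_g:=\psi_g(\CC_X[\dim X]),\qquad \Phi_g:=\phi_g(\CC_X[\dim X]),
\]
and we view these as perverse sheaves on $X$. Assume that $g$ vanishes identically on no component of $X$. Then $\CC_{\{g=0\}}[\dim X-1]$ is perverse, so that there is an exact sequence
\begin{equation}\label{ses}
0\to\CC_{\{g=0\}}[\dim X-1]\to\Psi_g\to\Phi_g\to0 .
\end{equation}

The Euler function of a complex $K$ is $x\mapsto\sum_j(-1)^j\dim \mathcal H^j(K)_x$.

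\begin{fact}\label{chi}{\rm({\bf Euler functions})}
The Euler function of $\phi_gK$ depends only on that of $K$, and it does so linearly \cite[Ch.~2]{sc}. A perverse sheaf with zero Euler function is zero, as one sees at a general point of its support.
\end{fact}

\begin{fact}\label{beil}{\rm({\bf Beilinson's description of nearby cycles} \cite{be})}
Let $j:\{g\ne0\}\to X$ be the open embedding. For a local system $L$ on $\{g\neq0\}$, the complex $j_!L[\dim X]$ is perverse. Locally on $X$, each generalized eigenspace of monodromy in $\Psi_g$ is isomorphic to the kernel of $j_!L[\dim X]\to j_*L[\dim X]$, where $L$ is the pull-back by $g$ of a sufficiently large Jordan block on $\CC^*$.
\end{fact}

\subsection{The $V$-filtration and Hodge module formalism}\label{vf}$\;$

The references for this subsection are \cite{sa1,sa2}. We use left $\DD$-modules. We ignore uniform shifts in the indexing of Hodge filtrations, as they play no role below.

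Let $g$ be a function on a manifold $X$, as above. The direct image of $\OO_X$ by the graph of $g$ in $X\times\CC_s$ is
\[
\BB_g=\bigoplus_{j\ge0}\OO_X\,\partial_s^j\delta,\qquad
F_p\BB_g=\bigoplus_{j\le p}\OO_X\,\partial_s^j\delta .
\]
Here $s\delta=g\delta$, and $\xi\delta=-\xi(g)\partial_s\delta$ for a vector field $\xi$ on $X$. In particular, $s$ acts on $\gr^F\BB_g$ as multiplication by $g$. We set $\theta:=\partial_ss$.

\begin{fact}\label{km}{\rm({\bf The Kashiwara--Malgrange filtration})}
The module $\BB_g$ has a decreasing, exhaustive, left continuous and locally discrete filtration $V^\beta$, $\beta\in\QQ$, by $\DD_X[s,\theta]$-submodules, such that:
\begin{enumerate}
\item each $V^\beta$ is coherent over $\DD_X[s,\theta]$;
\item $\partial_sV^\beta\subset V^{\beta-1}$ and $sV^\beta\subset V^{\beta+1}$, the latter being an equality for $\beta>0$;
\item $\theta-\beta$ is nilpotent on $\gr_V^\beta=V^\beta/V^{>\beta}$, locally on $X$.
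\end{enumerate}
\end{fact}

We write $F_pV^\beta=F_p\cap V^\beta$, and we denote by $F_p\gr_V^\beta$ its image in $\gr^\beta_V$. These are coherent $\OO_X$-modules. The filtered $\DD$-module $(M,F)$ of any mixed Hodge module has a filtration of the same kind along the zero locus of a coordinate $t$. The case of $\BB_g$ is that of the coordinate $s$.

\begin{fact}\label{mhm}{\rm({\bf Hodge modules along a coordinate} \cite[\S3.2, \S5.1]{sa1}, \cite[\S2]{sa2})}
Let $(M,F)$ and $t$ be as above.
\begin{enumerate}
\item The map $t:F_pV^\beta M\to F_pV^{\beta+1}M$ is bijective for $\beta>0$. The map $\partial_t:F_p\gr_V^{\beta+1}M\to F_{p+1}\gr_V^\beta M$ is bijective for $\beta<0$.
\item The filtered modules $\bigoplus_{0<\alpha\le1}\gr_V^\alpha M$ and $\bigoplus_{0\le\alpha<1}\gr_V^\alpha M$ underlie the mixed Hodge modules $\psi_tM$ and $\phi_tM$; in particular, their filtrations are good. The summands are the generalized eigenspaces of monodromy.
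\item The operators $\partial_tt-\alpha$ define a morphism of mixed Hodge modules $N:\psi_tM\to\psi_tM(-1)$. Morphisms of mixed Hodge modules are strict for $F$.
\item Up to a shift, the pull-back of $M$ to $\{t=0\}$ is the complex $\partial_t:\gr^1_VM\to\gr^0_VM$. The pull-back to a coordinate subspace is obtained by iterating this construction, in any order. Thus the filtered $\DD$-modules underlying its cohomology depend only on $(M,F)$, and they do so functorially.
\end{enumerate}
\end{fact}

The mixed Hodge structure on the cohomology of the Milnor fiber of $g$ at $x$ is the one on the cohomology of the pull-back of $\Psi_g$ to $x$. The other invariants in Theorem \ref{main} are described as follows.

\begin{fact}\label{inv}{\rm({\bf Invariants in terms of $F$ and $V$})}
Let $x$ be a zero of $g$.
\begin{enumerate}
\item For rational $c>0$ and $0<\epsilon\ll1$, we have $\JJ(g^{c-\epsilon})\delta=F_0V^c$ and $\JJ(g^{c})\delta=F_0V^{>c}$ \cite[Thm.~0.1]{bs}. Hence the jumping numbers at $x$ are the $c$ with $(F_0\gr_V^c)_x\ne0$. The smallest one, $\lambda$, is the log canonical threshold.
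\item For an integer $p\geq0$ and a rational $\alpha\in(0,1]$, we have $\me_x(g)\ge p+\alpha$ if and only if $F_p\BB_g\subset V^\alpha$ at $x$; see \cite{sa3} and \cite[\S6]{mp}. Equivalently, $(F_p\gr_V^\beta)_x=0$ for all $\beta<\alpha$.
\item The largest root of the local Bernstein--Sato polynomial $b_{g,x}$ is $-\lambda$. Its multiplicity is the least $k$ such that $N^k(F_0\gr_V^\lambda)_x=0$.
\end{enumerate}
\end{fact}

Let us recall the reason for (3). The minimal polynomial of $-\theta$ on $E/sE$, where $E=\DD_{X,x}[\theta]\delta$, is $b_{g,x}$. We have $E\subset V^\lambda$ and $sE\subset V^{\lambda+1}$. Since $\BB_{g,x}=\sum_j\partial_s^jE$, Fact \ref{km} also gives $V^\beta\subset sE$ for $\beta\gg0$. The generalized $\lambda$-eigenspace of $\theta$ on $E/sE$ is therefore the image of $E$ in $\gr_V^\lambda$. This image is generated over $\DD_{X,x}[\theta]$ by $F_0\gr^\lambda_V=\OO_{X,x}[\delta]$, and $\theta$ is central in that ring.

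\section{Nearby cycles along a trivialization}\label{core}

By Fact \ref{inv}, we must compare the supports of the coherent sheaves $F_p\gr_V^\beta\BB_{f_a}$ as $a$ varies. A homeomorphism does not act on these sheaves. We get around this in two steps. In \S\ref{sub}, we show that a trivialization controls all the perverse subquotients of $\Psi_G$, and with them the supports of the sheaves $F_p\gr_V^\beta\BB_G$ on the total space. In \S\ref{restr}, we show that the latter sheaves restrict to their counterparts on the fibers.

\subsection{Subquotients of topologically constant perverse sheaves}\label{sub}$\;$

Let $h$ be a germ of homeomorphism of $(\CC^n\times\CC,0)$ commuting with $t$. Let $B$ be a small open ball around the origin on which $h^{-1}$ is defined, and set $r:=\mathrm{pr}_1\circ h^{-1}:B\to\CC^n$. A \emph{box} is an open subset of $B$ of the form $h(U\times\Delta')$, with $U$ a ball and $\Delta'$ a disk. Boxes form a basis of the topology.

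We fix a complex analytic Whitney stratification $\mathcal S$ of $B$ with finitely many strata, all connected. It need not be related to $h$ in any way.

\begin{defi}\label{tc}
We denote by $\TT$ the category of $\mathcal S$-constructible complexes on $B$ whose cohomology sheaves are locally constant along the fibers of $r$. A subset of $B$ is \emph{saturated} if it meets every box $h(U\times\Delta')$ in a set of the form $h(Z_0\times\Delta')$.
\end{defi}

\begin{lm}\label{elem}
The category $\TT$ is stable under shifts, cones and ordinary truncations. Moreover, for $K\in\TT$:
\begin{enumerate}
\item $\Supp K$ is saturated;
\item $\phi_{t-a}K=0$ for every $a$;
\item if $i:Z\to B$ is a closed saturated union of strata, with open complement $j$, then $i_*i^*K$, $j_!j^*K$ and $j_*j^*K$ are in $\TT$.
\end{enumerate}
\end{lm}

\begin{proof}
The first assertion is checked on the fibers of $r$. On a box we have $K\simeq r^*K_0$ for some complex $K_0$ on $U$, by \cite[Prop.~2.7.8]{ks}. This gives (1).

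For $U'\subset U$ open and $C$ a contractible manifold, we have $R\Gamma(U'\times C,\mathrm{pr}_1^*K_0)=R\Gamma(U',K_0)$. Taking for $C$ the universal cover of a punctured disk gives (2). Taking for $C$ a disk, and for $U'$ the complement of $Z_0$ in a ball, shows that $j_*j^*K$ is again a pull-back by $r$ on each box. The rest of (3) is clear.
\end{proof}

The proof of the next proposition uses an intrinsically defined open stratum. This device comes from the proof by Goresky and MacPherson of the topological invariance of intersection cohomology \cite[\S4]{gm}.

\begin{pr}\label{serre}{\rm({\bf Constancy passes to subquotients})}
If $K\in\TT$ is perverse, then every perverse subquotient of $K$ is in $\TT$.
\end{pr}

\begin{proof}
Let $0\ne K\in\TT$ be any complex, and set $Y=\Supp K$ and $k=\dim Y$. Let $Y^\circ\subset Y$ be the set of points having a neighborhood in $Y$ which is a topological $2k$-manifold, and on which the cohomology sheaves of $K$ are locally constant. It is open in $Y$, and it contains the $k$-dimensional strata of $Y$.

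Whether a point lies in $Y^\circ$ depends only on the local homeomorphism type of $Y$ together with these sheaves. Hence $Y^\circ$ is a union of strata, by the local topological triviality of $\mathcal S$ along its strata. For the same reason it is saturated, because $K$ is a pull-back on each box. Thus $Z:=Y\setminus Y^\circ$ is a closed saturated union of strata of dimension $<k$. Let $i$ be its embedding in $B$, and $j$ that of its complement.

We make a remark on a local system $L$ on a connected component $Y'$ of $Y^\circ$. Since $Y'$ is a $2k$-manifold, both $L[k]$ and its Verdier dual are concentrated in degree $-k$. It follows that $L[k]$ is perverse, and has no non-zero subobject or quotient with support of dimension $<k$. It is therefore the intermediate extension of its restriction to the union $Y''$ of the $k$-dimensional strata of $Y'$. A closed subset of topological dimension $\le 2k-2$ does not disconnect a connected $2k$-manifold. Applying this to $Y'$ and to its universal cover, we see that $Y''$ is connected, and that $\pi_1(Y'')\to\pi_1(Y')$ is onto. We conclude that $L[k]$ is a simple perverse sheaf whenever $L$ is simple.

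\smallskip
\emph{Step 1: $\TT$ is stable under perverse truncation.} We use induction on $k$. By the remark, the perverse truncations of $j^*K$ are ordinary truncations. Define $K'$ by the distinguished triangle
\[
K'\to K\to j_*\,{}^p\tau_{>0}\,j^*K\rightsquigarrow .
\]
Then $K'\in\TT$, by Lemma \ref{elem}. By the construction of glued $t$-structures \cite[1.4.10]{bbd}, there is a distinguished triangle
\[
{}^p\tau_{\le0}K\to K'\to{}^p\tau_{>0}\,i_*i^*K'\rightsquigarrow .
\]
The last term is in $\TT$ by induction, and so the first term is too.

In particular, kernels, images and cokernels of morphisms between perverse objects of $\TT$ are in $\TT$.

\smallskip
\emph{Step 2: a perverse $K\in\TT$ has a finite composition series with factors in $\TT$.} We use induction on $k$ and, for fixed $k$, on the sum of the ranks of $K$ along the $k$-dimensional strata.

The restriction of $K[-k]$ to $Y^\circ$ is a local system. Choose a simple local subsystem $L$ on one component. Its extension by zero is in $\TT$. By Lemma \ref{elem} and Step 1, the category $\TT$ then contains ${}^p\mathcal H^0(j_!L[k])$, the simple perverse sheaf $j_{!*}L[k]$, and the image $K_1$ of the morphism ${}^p\mathcal H^0(j_!L[k])\to K$.

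The kernel of this last morphism is supported on $Z$. Hence $K_1$ surjects onto $j_{!*}L[k]$, with kernel supported on $Z$. The inductive hypothesis applies to that kernel and to $K/K_1$, which completes Step 2.

\smallskip
By the Jordan--H\"older theorem, any subquotient of $K$ is an iterated extension of some of these factors. It is therefore in $\TT$.
\end{proof}

\subsection{Compatibility of the filtrations with restriction to a fiber}\label{restr}$\;$

In this subsection, $t$ is a submersion on a manifold $\XX$, and $X=\{t=0\}$.

\begin{lm}\label{hodge}
Let $(M,F)$ underlie a mixed Hodge module on $\XX$ whose perverse sheaf is killed by $\phi_t$. Then $t$ is injective on $M$, and
\begin{equation}\label{strict}
F_pM\cap tM=tF_pM .
\end{equation}
The pull-back of $M$ to $X$ is concentrated in one degree, where it is $M/tM$ with the quotient filtration. This filtration is good over $\DD_X$.
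\end{lm}

\begin{proof}
Consider the $V$-filtration along $t$. By Fact \ref{mhm}.(2), we have $\gr_V^\alpha M=0$ for $0\le\alpha<1$. By Fact \ref{mhm}.(1), we then have $\gr_V^\beta M=0$ for $\beta<1$ and for $1<\beta<2$. Thus $M=V^1M$ and $V^{>1}M=V^2M$. The bijection $t:F_pV^1M\to F_pV^2M$ gives the injectivity of $t$, the equality $V^2M=tM$, and (\ref{strict}). Since $\gr_V^1M=M/tM$ and $\gr_V^0M=0$, the remaining assertions follow from Fact \ref{mhm}.(2),(4).
\end{proof}

\begin{pr}\label{bc}{\rm({\bf Base change for $F$ and $V$})}
Let $G$ be holomorphic on $\XX$, and suppose that $g:=G|_X$ vanishes identically on no component of $X$. Assume that $\phi_t\Psi_G=0$. Then, for all $p$ and $\beta$:
\begin{enumerate}
\item $t$ is injective on $\BB_G/V^\beta\BB_G$;
\item the restriction map $\BB_G\to\BB_G/t\BB_G=\BB_g$ sends $F_pV^\beta\BB_G$ onto $F_pV^\beta\BB_g$;
\item it induces isomorphisms
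\[
F_p\gr_V^\beta\BB_G\,\big/\,tF_p\gr_V^\beta\BB_G\ \xrightarrow{\ \simeq\ }\ F_p\gr_V^\beta\BB_g .
\]
\end{enumerate}
\end{pr}

\begin{proof}
We work with stalks at a point $x\in X$. If $g(x)\neq0$, then both $V$-filtrations are trivial, so we assume that $g(x)=0$. Until Step 3, the letter $V$ refers to $\BB_G$.

By (\ref{ses}) and the exactness of $\phi_t$, we also have $\phi_t\Phi_G=0$. By Fact \ref{mhm}.(1),(2), each $(\gr_V^\beta,F)$ is, up to a shift of $F$, a direct summand of the filtered $\DD$-module of $\Psi_G$ or of $\Phi_G$. Hence Lemma \ref{hodge} shows that $t$ is injective on $\gr_V^\beta$, that (\ref{strict}) holds for $\gr_V^\beta$, and that $\gr_V^\beta/t\gr_V^\beta$ has a good quotient filtration. Since $V$ is discrete and exhaustive, (1) follows.

The restriction map commutes with $s$, with $\partial_s$, and with vector fields tangent to the fibers of $t$. Let $U^\beta\subset\BB_g$ be the image of $V^\beta$. This is a filtration by $\DD_X[s,\theta]$-submodules which satisfies (2) and (3) of Fact \ref{km}. By (1), we have $V^\beta\cap t\BB_G=tV^\beta$, so that
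\begin{equation}\label{gru}
\gr_U^\beta=\gr_V^\beta/t\gr_V^\beta .
\end{equation}

\smallskip
\emph{Step 1: $F_pU^\beta:=F_p\BB_g\cap U^\beta$ is the image of $F_pV^\beta$.} An element of $F_pU^\beta$ has a lift $u\in F_p\BB_G$ of the form $u=v+tw$, with $v\in V^\beta$. Suppose that $u\in V^\gamma$ for some $\gamma<\beta$. Then $w\in V^\gamma$, by (1). By (\ref{strict}), the class of $u$ lies in
\[
F_p\gr_V^\gamma\cap\, t\gr_V^\gamma=tF_p\gr_V^\gamma .
\]
We can thus change $u$ by an element of $tF_pV^\gamma$ so as to have $u\in V^{>\gamma}$. After finitely many such changes, $u\in F_pV^\beta$.

In particular, (\ref{gru}) identifies the filtration induced by $F$ on the left with the quotient filtration on the right.

\smallskip
\emph{Step 2: $U^1$ is finitely generated over $\DD_{X,x}$.} By Step 1 and Fact \ref{mhm}.(1), we have $sF_pU^1=F_pU^2$. Since $s$ acts on $\gr^F\BB_g$ as $g$, it follows that
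\[
\gr^FU^1\big/\,g\cdot\gr^FU^1=\gr^FU^1/\gr^FU^2 .
\]
The right-hand side is a finite iterated extension of the modules $\gr^F\gr_U^\gamma$, with $1\le\gamma<2$. It is therefore finitely generated over $\gr^F\DD_{X,x}$.

Each $\gr^F_pU^1$ is an ideal of $\OO_{X,x}$, and $g(x)=0$. By Nakayama's lemma, applied in each degree $p$, lifts of homogeneous generators generate $\gr^FU^1$. Step 2 follows.

\smallskip
\emph{Step 3: $U$ is the $V$-filtration of $\BB_g$.} This is the usual uniqueness argument. Let $A$ and $A'$ be these two filtrations, in either order. Since $A^1$ is finitely generated, it is contained in some $A'^{\gamma_0}$. Then $A^{k+1}=s^kA^1\subset A'^{\gamma_0+k}$ for all $k\geq0$.

Let $u\in A^\beta\cap A'^\gamma$, with $\gamma<\beta$. There is a polynomial $P$, all of whose roots are $\ge\beta$, such that $P(\theta)u$ lies in $A^{k+1}$ with $\gamma_0+k>\gamma$. Thus $P(\theta)u\in A'^{>\gamma}$. As $P(\theta)$ is invertible on $\gr_{A'}^\gamma$, we get $u\in A'^{>\gamma}$. By iterating, we find $A^\beta\subset A'^\beta$. By symmetry, $A=A'$.

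\smallskip
Steps 1 and 3 give (2). Together with (\ref{gru}) and (\ref{strict}), they give (3).
\end{proof}

\section{Families of hypersurfaces}\label{appl}

\subsection{Families with constant local Euler characteristics}\label{eul}$\;$

\begin{proof}[Proof of Theorem \ref{euler}]
Let $G$ be a local equation for $D$, let $j$ be the embedding of $\{G\neq0\}$, and fix $a\in\Delta$.

The assumption says that $\phi_{t-a}\CC_D$ has zero Euler function. Since $\phi_{t-a}\CC_\XX=0$, the same is true of $\phi_{t-a}j_!\CC$. For any local system $L$, the Euler function of $j_!L$ is $\operatorname{rk}L$ times that of $j_!\CC$. By Fact \ref{chi}, the perverse sheaf $\phi_{t-a}j_!L[\dim\XX]$ is zero. By exactness, this vanishing is inherited by subquotients; cf.\ the proof of \cite[Lemma~3.1.5]{dm}. Fact \ref{beil} now gives $\phi_{t-a}\Psi_G=0$, so that Proposition \ref{bc} applies to every fiber.

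Part (i) is the case $p=0$ of Proposition \ref{bc}.(1),(2), in view of Fact \ref{inv}.(1). Jumping numbers are rational and discrete, so rational values of $c$ suffice.

For (ii), consider the set of points of $\XX$ at which a given $c$ is a jumping number of $D$, or the set of points at which $\me<p+\alpha$. Locally, these are the supports of the coherent sheaves
\[
F_0\gr_V^c\BB_G\qquad\text{and}\qquad F_p\BB_G/F_pV^\alpha\BB_G .
\]
By Proposition \ref{bc}, both sheaves are flat over $\Delta$, and they restrict to the corresponding sheaves on each fiber. The image in $\Delta$ of either set is open by flatness, and closed by properness. It is thus empty or equal to $\Delta$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{proj}]
It is enough to show that the perverse sheaf $K=\phi_{t-a}\CC_D[n]$ vanishes for every $a$. Suppose that its support has dimension $k\ge0$, and let $\Lambda\subset\PP^n$ be a general linear subspace of codimension $k$.

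Vanishing cycles commute with restriction to a transversal slice \cite[\S4.3]{sc}. The complex $K|_\Lambda$ is non-zero, is supported at finitely many points, and is concentrated in one degree. By proper base change,
\[
\chi(D_b\cap\Lambda)-\chi(D_a\cap\Lambda)=\pm\chi(\Lambda,K|_\Lambda)\neq0
\]
for $b\ne a$ close to $a$. On the other hand, $\chi(D_b\cap\Lambda')$ is constant for $(\Lambda',b)$ outside a proper analytic subset of the product of the Grassmannian with a neighborhood of $a$. So a general $\Lambda$ is general for $D_a$ and for all such $D_b$. This contradicts the assumption.
\end{proof}

\subsection{Two examples}\label{exs}$\;$

\begin{ex}{\rm({\bf The embedding is needed})}
Let $f_t=(x+t^3)^2-(y+t^2)^3$. The map
\[
(u,t)\mapsto\big((u+t)^3-t^3,\ (u+t)^2-t^2,\ t\big)
\]
trivializes the family of zero sets, together with the axis, and Theorem \ref{euler} applies. Nevertheless, the threshold at the origin is $5/6$ for $t=0$, and it is $1$ for $t\ne0$. Thus the flatness of the multiplier ideals does not by itself imply Theorem \ref{main}.
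\end{ex}

\begin{ex}{\rm({\bf Codimension one is needed})}
Consider the complete intersection curves in $\CC^3$ defined by
\[
I_t=(x^3+y^3-tz,\ z^3-x^9-2y^9).
\]
They are homogeneous for the weights $(1,1,3)$. For $t$ small, each is the union of the closures of the orbits of nine distinct points of the plane $x=1$. Choose a compactly supported isotopy of that plane which follows these points. Extend it equivariantly, and by the identity on $x=0$. The result is an ambient topological trivialization.

Since $I_0\subset(x,y,z)^3$, the threshold of $I_0$ is at most $1$. For $t\ne0$, the curve is an ordinary nine-fold point on a smooth surface, and the threshold of $I_t$ is $1+2/9$.
\end{ex}

\subsection{Proof of Theorem \ref{main} on topologically trivial families}\label{pf}$\;$

\begin{proof}
Let $h$ be a trivialization. Choose a Whitney stratification of a neighborhood of the origin for which $\Psi_G$ and $\CC_{\{G=0\}}$ are constructible. On a sufficiently small ball $B$, the connected components of its strata form a stratification $\mathcal S$ as in \S\ref{sub}. Let $A$ be the intersection of $B$ with the axis. It is a disk contained in a fiber of $r$.

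\smallskip
\emph{The nearby cycles are in $\TT$.} Up to a shift, $\Psi_G$ is the restriction to $\{G=0\}$ of $q_*\CC$, where
\[
q:\{(z,w)\in B\times\CC \mid G(z)=e^w\}\to B
\]
is the projection. On a box, the set $\{G\neq0\}$ is identified by $h$ with $(U\setminus\{f_0=0\})\times\Delta'$, and $q$ is a covering of this set. Since $\Delta'$ is contractible, this covering is the product of $\Delta'$ with a covering of $U\setminus\{f_0=0\}$. Thus $q_*\CC$ is a pull-back by $r$ on each box. The set $\{G=0\}$ is saturated, and so $\Psi_G\in\TT$. By (\ref{ses}), we also have $\Phi_G\in\TT$.

By Lemma \ref{elem}.(2), Proposition \ref{bc} applies to every fiber of $t$ on $B$.

\smallskip
\emph{The supports follow the axis.} We claim that:
\begin{equation}\label{claim}
\parbox{0.8\textwidth}{for every $\beta$ and every coherent $\OO_B$-submodule $\mathcal E\subset\gr_V^\beta\BB_G$, the set $\Supp\mathcal E$ either contains $A$ or is disjoint from it.}
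\end{equation}
Indeed, $\mathcal E$ has the same support as the holonomic submodule $\DD_B\cdot\mathcal E$, and hence as the de Rham complex of the latter. That complex is isomorphic to a perverse subsheaf of $\Psi_G$ or of $\Phi_G$. By Proposition \ref{serre} it is in $\TT$, so that its support is closed and saturated. Such a set meets $A$ in an open and closed subset, and (\ref{claim}) follows.

\smallskip
\emph{Proof of (i) and (ii).} Let $(0,a)\in A$. By Proposition \ref{bc}.(3) and Nakayama's lemma,
\[
(F_p\gr_V^\beta\BB_{f_a})_0\neq0
\quad\Longleftrightarrow\quad
(0,a)\in\Supp F_p\gr_V^\beta\BB_G .
\]
By (\ref{claim}), the set of pairs $(p,\beta)$ for which this holds does not depend on $a$. By Fact \ref{inv}.(1),(2), this set determines the jumping numbers and the minimal exponent.

\smallskip
\emph{Proof of (iii).} Let $\lambda\in(0,1]$ be the common threshold. Set $M=\gr_V^\lambda\BB_G$ and $M'=N^kM$, with the filtration induced from $M$. By the strictness of $N^k$, we have $F_kM'=N^kF_0M$.

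The modules $M'$ and $M/M'$ are filtered direct summands of mixed Hodge modules, namely of the image and of the cokernel of $N^k$ on $\Psi_G$. These are killed by $\phi_{t-a}$. Applying Lemma \ref{hodge} first to $M/M'$ and then to $M'$, we get
\[
F_kM'\cap(t-a)M=F_kM'\cap(t-a)M'=(t-a)F_kM' .
\]
The isomorphism of Proposition \ref{bc}.(3) commutes with $N$. It therefore identifies $N^kF_0\gr_V^\lambda\BB_{f_a}$ with $F_kM'/(t-a)F_kM'$. By Nakayama's lemma and (\ref{claim}), whether this sheaf vanishes at the origin does not depend on $a$. We conclude by Fact \ref{inv}.(3).

\smallskip
\emph{Proof of (iv).} We compute the pull-back of the mixed Hodge module $\Psi_G$ to the point $(0,a)$ in two ways, keeping track of the eigenvalues of monodromy.

First, we restrict to the fiber $t=a$. By Lemma \ref{hodge} and Proposition \ref{bc}.(3), we obtain a single mixed Hodge module. It has the same filtered $\DD$-module as $\Psi_{f_a}$, with the same decomposition by eigenvalues. By Fact \ref{mhm}.(4), the Hodge numbers of its pull-back to the origin are those appearing in (iv), up to shifts of indices which do not depend on $a$.

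Second, we restrict to $A$. Since $\Psi_G\in\TT$, the complex $\Psi_G|_A$ has locally constant cohomology sheaves. Its cohomology objects $M^j$ in the category of mixed Hodge modules are thus killed by every $\phi_{t-a}$. By Lemma \ref{hodge}, the coherent sheaves $\gr^F_pM^j_\zeta$ on the disk $A$ are torsion-free, hence locally free. By the same lemma, their fibers at $a$ are the Hodge graded pieces of the pull-back to $(0,a)$. The dimensions of these pieces therefore do not depend on $a$, and (iv) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zar}]
Set $m_0=\mult_0f_0$, so that $m_0\geq m$. If $m=1$, then $\me(f_0)=\me(f_a)=\infty$, and $f_0$ is smooth.

Let $m\ge2$. By \cite[Thm.~E]{mp}, a polynomial of multiplicity $m\geq 2$ at the origin, whose initial form has a critical locus of dimension $e$, satisfies $(n-e)/m\le\me\le n/m$. Theorem \ref{main}.(ii) then gives
\[
\frac{n-e}{m}\le\me(f_a)=\me(f_0)\le\frac{n}{m_0}.
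\]
The inequality $e(m+1)<n$ is equivalent to $nm/(n-e)<m+1$. Hence $m_0=m$.
\end{proof}

\end{document}
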